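# Cutoff for the $ax+b$ chain modulo every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breuillard and Varjú proved, assuming the Riemann hypothesis for all Dedekind zeta functions, that the Markov chain $x_{n+1}=ax_n+b_n$ on $\mathbb F_p$ has a cutoff for most primes $p$ and most multipliers $a$. We prove cutoff unconditionally, for every large prime and all but $p/(\log p)^A$ multipliers, where $A$ is arbitrary. If the step law is not uniform on its support, the cutoff has an explicit Gaussian profile. If it is uniform, the window is bounded. We also prove cutoff over all finite fields. The main tool is an entropy inequality for sums of random variables that are almost invariant under multiplication by $a$.

## 1. Introduction

Let $\mathbb F$ be a finite field with $q$ elements and put $L=\log q$. Let $b_0,b_1,\dots$ be independent with a common law $\mu$ on $\mathbb F$, with support $\Omega$. For $a\in\mathbb F^\times$ consider the chain
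$$x_{n+1}=ax_n+b_n .$$
Let $\mu_a^{(n)}$ be the law of $x_n$ when $x_0=0$, and let $\pi$ be the uniform law. Put
$$d_a(n)=\|\mu_a^{(n)}-\pi\|_{TV},\qquad \chi_a^2(n)=q\,\|\mu_a^{(n)}-\pi\|_2^2 .$$
Both quantities are non-increasing in $n$, and neither depends on the choice of $x_0$. Let $T_a(\delta)$ be the least $n$ with $d_a(n)\le\delta$, and let $T_a^{(2)}(\delta)$ be the least $n$ with $\chi^2_a(n)\le\delta^2$.

Let $H$ and $V$ be the mean and variance of $\log(1/\mu(b_0))$. Thus $H$ is the entropy of $\mu$, and $V=0$ exactly when $\mu$ is uniform on $\Omega$. Also put
$$H_2=-\log\sum_x\mu(x)^2,\qquad I_n=\sum_{i<n}\log\frac1{\mu(b_i)} .$$

### 1.1. Previous results

The study of this chain goes back to Chung, Diaconis and Graham [CDG]. Take $q=p$ prime, and let $\mu$ be the reduction of a fixed finitely supported law on $\mathbb Z$ with at least two atoms. For typical multipliers, the best results I know of are those of Breuillard and Varjú [BV].

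* For every prime and most $a$, the mixing time is $O(\log p\log\log p)$ [BV, Theorem 1].
* Outside a set of primes with convergent reciprocal sum, and for most $a$, it is at most $5(\log p)/H_2$ [BV, Theorem 2].
* Assume the Riemann hypothesis for all Dedekind zeta functions (GRH). Then for most primes and most $a$, one has $T_a(\delta)=(\log p)/H+O(\sqrt{\log p})$ and $T^{(2)}_a(\delta)=(\log p)/H_2+O(1)$ [BV, Theorem 3, Corollary 4, Theorem 7].

For all $a$ of large enough multiplicative order, Konyagin's estimates [Kon] give the bound $(\log p)^{2+o(1)}$; see [BV, §2]. For a fixed integer multiplier, Eberhard and Varjú [EV] proved cutoff modulo almost all integers coprime to it, a statement that does not cover the primes.

Kogler [Kog] recently proved without GRH that random $0,1$ polynomials are irreducible with high probability. A conditional irreducibility theorem is one input of [BV]. However, [BV] uses GRH again in the prime ideal theorem, and that step also requires averaging over $p$. Blachar, Breuillard and Kozma [BBK, §1] give a recent account of the problem of reaching the entropy bound.

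### 1.2. New results

**Theorem 1.** *Let $0<\alpha\le 1/2$ and $A\ge1$. There is $c>0$ depending only on $\alpha$, and there are $C,q_0$ depending only on $\alpha$ and $A$, such that the following holds.*

*Let $q\ge q_0$. Suppose that $\mu(x)\ge\alpha$ for all $x\in\Omega$ and that $\Omega$ is not a coset of an additive subgroup of $\mathbb F$. Then for all but at most $q/L^A$ multipliers $a$, and for all $n\ge1$,*
$$\mathbb P(I_n\le L-\log L)-L^{-1}\ \le\ d_a(n)\ \le\ \mathbb P(I_n\le L+C\log L)+L^{-c},\tag{1}$$
$$qe^{-nH_2}-1\ \le\ \chi_a^2(n)\ \le\ Cqe^{-nH_2}+L^{-c}.\tag{2}$$

In a large prime field, the condition on cosets says only that $|\Omega|\ge2$. In the setting of [BV] we obtain the following, where $\Phi$ is the standard normal distribution function.

**Corollary 2.** *Fix $A\ge1$ and a finitely supported law $\mu$ on $\mathbb Z$ with at least two atoms. For every sufficiently large prime $p$, all but at most $p/(\log p)^A$ multipliers $a\in\mathbb F_p^\times$ have the following properties, for each fixed $\delta\in(0,1)$.*

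1. *If $V>0$, then for some $c=c(\mu)>0$,*
$$\sup_{n\ge1}\left|d_a(n)-\Phi\!\left(\frac{\log p-nH}{\sqrt{nV}}\right)\right|\le(\log p)^{-c}.$$
*Consequently*
$$T_a(\delta)=\frac{\log p}{H}+\big(\Phi^{-1}(1-\delta)+o(1)\big)\sqrt{\frac{V\log p}{H^3}} .$$
2. *If $V=0$, then $T_a(\delta)=(\log p)/H+O_{\mu,A,\delta}(1)$.*
3. *In both cases, $T_a^{(2)}(\delta)=(\log p)/H_2+O_{\mu,A,\delta}(1)$.*

This removes both GRH and the exceptional primes from the cutoff theorems of [BV]. The Gaussian profile was not obtained there even under GRH.

Cutoff itself does not require the condition on cosets.

**Theorem 3.** *Let $0<\varepsilon<1$ and $q\ge q_0(\alpha,A,\varepsilon)$. Suppose that $|\Omega|\ge2$ and $\mu\ge\alpha$ on $\Omega$. For all but at most $q/L^A$ multipliers $a$,*
$$d_a(n)\ge1-\varepsilon\ \text{ if } n\le(1-\varepsilon)L/H,\qquad d_a(n)\le\varepsilon\ \text{ if } n\ge(1+\varepsilon)L/H .$$

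Some multipliers must be excluded; see [BV, §7.2]. Our error terms and exceptional proportions are powers of $1/L$. Under GRH and for most primes, the estimates of [BV] can make both as small as $\exp(-c\sqrt L/\log L)$, at times beyond the cutoff window. We do not recover that range.

### 1.3. Method

We start from an observation of [BV]. A nonzero polynomial of degree less than $n$ has fewer than $n$ roots, so averaging over $a$ gives the expected $\ell^2$ bound up to a factor polynomial in $L$. We remove this factor without varying the field.

We attach an *energy* to each frequency $\xi\in\mathbb F$. Root counting shows that at most $L^{O(1)}e^E$ frequencies have energy at most $E$. Now add $s$ such frequencies, after multiplying them by random signs and random small powers of $a$. The expected energy of the sum is at most about $sE$. Its entropy is almost $s$ times that of one summand (Proposition 5). Applying the count to the sum and dividing by $s$ removes the polynomial loss. Frequencies whose energy is of order $L$ are handled separately.

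Shifting frequencies by powers of $a$ appears in [CDG] and [BV]. Adding frequencies of small energy is in the spirit of Halász [Ha]. Lemma 6 is a form of the edge-isoperimetric inequality for the cube; see [SY] for related results on dissociated sets of popular differences. We also use the method of types, Fano's inequality and the Bhattacharyya bound from information theory (for background, see [CT]). A similar entropic description of cutoff holds for random abelian Cayley graphs [HO].

## 2. Conventions and root counting

Logarithms are natural. Except in Section 3, constants depend only on $\alpha$ and $A$, and $q$ is sufficiently large in terms of these. Unnumbered constants $c,C>0$ may change from line to line. With $\kappa=|\Omega|$, we have
$$\kappa\le1/\alpha,\qquad \alpha\le H_2\le H\le\log(1/\alpha).$$

We write $\operatorname{Ent}$ for Shannon entropy and $\mathbb E_a$ for the average over $a\in\mathbb F$. A set of multipliers is *negligible* if it has at most $CqL^{-A-1}$ elements. We will discard a bounded number of negligible sets.

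Fix a nontrivial additive character $\psi$ of $\mathbb F$. For $b\in\mathbb F^n$ put $P_b(a)=\sum_{i<n}b_ia^i$. If $b$ has law $\mu^{\otimes n}$, then $P_b(a)$ has law $\mu_a^{(n)}$.

**Lemma 4** (after [BV]). *Let $\sigma$ be a nonnegative measure on $\mathbb F^n$ with total mass at most $1$ and all atoms at most $1/q$. Put*
$$\operatorname{Col}_a(\sigma)=q\sum_{b,b'}\sigma(b)\sigma(b')\,\mathbf 1\{P_b(a)=P_{b'}(a)\}.$$
*Then $\mathbb E_a\operatorname{Col}_a(\sigma)\le n$. Moreover, for every $a$ and every complex function $w$ with $|w|\le1$,*
$$\sum_{\xi\in\mathbb F}\Big|\sum_b\sigma(b)w(b)\psi(\xi P_b(a))\Big|^2\le\operatorname{Col}_a(\sigma).$$

*Proof.* The terms $b=b'$ contribute at most $1$ to the average. If $b\ne b'$, then $P_b-P_{b'}$ has at most $n-1$ roots, so the remaining terms contribute at most $n-1$. For the second assertion, expand the square and use orthogonality of characters. ∎

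## 3. Entropy of sums

Let $m\ge2$. Call $a\in\mathbb F$ *$m$-free* if the map
$$(\epsilon_j)_{j<m}\mapsto\sum_{j<m}\epsilon_ja^j$$
is injective on $\{0,1,-1\}^m\subset\mathbb F^m$. An element that is not $m$-free is a root of a nonzero polynomial in $\mathbb F[x]$ of degree less than $m$ with coefficients in $\{0,\pm1,\pm2\}$. Hence there are at most $m5^m$ such elements.

**Proposition 5.** *Given $R\ge1$, $\gamma>0$ and an integer $s\ge1$, the following holds for all $m\ge m_0(R,\gamma,s)$. Let $a$ be $m$-free, and let $S\subset\mathbb F$ satisfy $1\le|S|\le m^R$. Put*
$$X=\epsilon a^j\xi,$$
*where $\epsilon\in\{\pm1\}$, $j\in\{0,\dots,m-1\}$ and $\xi\in S$ are independent and uniform. Then independent copies $X_1,\dots,X_s$ of $X$ satisfy*
$$\operatorname{Ent}(X_1+\dots+X_s)\ge s\big(\operatorname{Ent}(X)-\gamma\log m\big).$$

We first prove a combinatorial lemma.

**Lemma 6.** *Let $a$ be $m$-free, $t\in\mathbb F^\times$, and $\emptyset\ne Y\subset\mathbb F$. Then*
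$$\#\{(x,j):0\le j<m,\ x\in Y,\ x+a^jt\in Y\}\le8|Y|\log_2(2|Y|).$$

*Proof.* Join two points of $Y$ if they differ by $\pm a^jt$ for some $j<m$. Each edge determines its index $j$ and accounts for at most two of the pairs being counted. Put $\ell=\lfloor\log_2|Y|\rfloor+1$. It suffices to show that there are fewer than $4\ell|Y|$ edges.

Suppose not. Repeatedly deleting vertices of degree less than $4\ell$ leaves a nonempty subgraph of minimum degree at least $4\ell$. Each index occurs on at most two edges at a vertex. So from a fixed vertex of this subgraph there are at least $(2\ell)^\ell$ walks of length $\ell$ that use no index twice. By freeness, the endpoint of such a walk determines its steps up to order. Hence
$$|Y|\ge(2\ell)^\ell/\ell!\ge2^\ell>|Y|,$$
a contradiction. ∎

*Proof of Proposition 5.* The variable $X$ takes at most $K=m^{R+2}$ values. Put $W_k=X_1+\dots+X_k$ and $h_k=\operatorname{Ent}(W_k)$, with $h_0=0$. In Steps 1–3 the integer $k$ is fixed, and $m$ is large in terms of $k$ and $R$.

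**Step 1: the law of $W_k$ has small overlap with its translates.** Let $f$ be the law of $W_k$ and put
$$\omega(t)=\sum_x\min\{f(x),f(x+t)\}.$$
Fix $t\ne0$. Apply Lemma 6 to the sets $\{f>\lambda\}$ and integrate over $\lambda>0$. These sets have at most $K^k$ elements, so
$$\sum_{i<m}\omega(a^it)\le8\log_2(2K^k).$$

The laws of $a^iX$ and $X$ are at total variation distance at most $i/m$. Hence the law $f_i$ of $a^iW_k$ satisfies $\|f_i-f\|_1\le2ki/m$, and
$$\omega(t)=\sum_x\min\{f_i(x),f_i(x+a^it)\}\le\omega(a^it)+4ki/m .$$
Averaging over $0\le i<\lfloor\sqrt m\rfloor$ gives
$$\omega(t)\le\frac{8\log_2(2K^k)}{\lfloor\sqrt m\rfloor}+\frac{4k}{\sqrt m}\le m^{-1/3}.$$
Write $f(x)f(x+t)$ as the minimum of the two factors times their maximum. Cauchy–Schwarz then gives
$$\sum_x\sqrt{f(x)f(x+t)}\le\sqrt{2\omega(t)}\le\sqrt2\,m^{-1/6}\qquad(t\ne0).\tag{3}$$

**Step 2: boundedly many noisy observations determine $X$.** Put $r=\lceil6(R+4)\rceil$, which does not depend on $k$. Let $O_l=X+W^{(l)}$ for $1\le l\le r$, where the $W^{(l)}$ are copies of $W_k$, independent of each other and of $X$.

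Estimate $X$ by a point $x'$ of its support that maximizes the likelihood $\prod_lf(O_l-x')$. Condition on $X=x$ and fix $x'\ne x$. By Markov's inequality and (3), the probability that $x'$ has likelihood at least that of $x$ is at most
$$\mathbb E\prod_{l=1}^r\sqrt{\frac{f(W^{(l)}+x-x')}{f(W^{(l)})}}\le2^{r/2}m^{-r/6}.$$
The estimate is therefore wrong with probability at most $K2^{r/2}m^{-r/6}\le1/m$. Fano's inequality gives
$$\operatorname{Ent}(X\mid O_1,\dots,O_r)\le\log2+\frac{\log K}m\le1.\tag{4}$$

**Step 3: a grid of copies.** The increment $h_i-h_{i-1}$ is the mutual information between $X_1$ and $W_i$. By data processing it is non-increasing in $i$; this is the Kaimanovich–Vershik inequality [KV]. So $h_i$ is concave in $i$, and $u_i=h_i/i$ is non-increasing.

Let $k\ge2$ and $M=k^r$. Place independent copies of $X$ at the $M$ points of $\{1,\dots,k\}^r$. Let $\mathcal S$ be the family of their sums along the $rM/k$ axis-parallel lines.

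The $r$ lines through a point have no other points in common. By (4), with $k-1$ in place of $k$, each copy of $X$ has entropy at most $1$ given $\mathcal S$. Hence
$$Mh_1\le\operatorname{Ent}(\mathcal S)+M .$$
The sum of all $M$ copies has entropy $h_M$. Given this total, each line sum has entropy $h_k+h_{M-k}-h_M$. Hence
$$\operatorname{Ent}(\mathcal S)\le h_M+\frac{rM}k\,(h_k+h_{M-k}-h_M).$$
By concavity,
$$\frac{h_M-h_{M-k}}k\ge\frac{h_{2M}-h_M}M=2u_{2M}-u_M\ge2u_{2M}-u_k .$$
Combining these three inequalities and using $u_M\le u_k$, we get
$$h_1\le1+u_k+2r\,(u_k-u_{2k^r}).\tag{5}$$

**Step 4: choice of $k$.** Put $k_0=\max(s,2)$, $k_{i+1}=2k_i^r$ and $D=\lceil4r(R+2)/\gamma\rceil$. The numbers $k_0,\dots,k_D$ depend only on $R,\gamma,s$. So for large $m$, inequality (5) holds for all of them.

All the $u_i$ lie in $[0,(R+2)\log m]$. Thus some $k=k_i$ with $i<D$ satisfies
$$u_k-u_{2k^r}\le\frac{\gamma\log m}{4r}.$$
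For this $k$, (5) gives
$$u_s\ge u_k\ge h_1-1-\tfrac\gamma2\log m\ge h_1-\gamma\log m .\qquad∎$$

## 4. Energy and a first count

Let $G$ be the group of functions from $\Omega$ to the unit circle, under pointwise multiplication. For $\xi\in\mathbb F$ define $z_\xi\in G$ by $z_\xi(x)=\psi(\xi x)$.

For a probability measure $\rho$ and a function $z$ of modulus one on its support, put
$$v_\rho(z)=1-\Big|\sum_x\rho(x)z(x)\Big|^2.$$
This is the variance of $z$, so
$$v_\rho(z)=\min_{\zeta\in\mathbb C}\sum_x\rho(x)|z(x)-\zeta|^2=\frac12\sum_{x,x'}\rho(x)\rho(x')|z(x)-z(x')|^2.\tag{6}$$
We write $v=v_\mu$.

### 4.1. An auxiliary step law

Since $\Omega$ is not a coset, there are $x^{(0)},x^{(1)},x^{(2)}\in\Omega$ with
$$x^*=x^{(0)}+x^{(1)}-x^{(2)}\notin\Omega .$$
Extend each $z\in G$ to $x^*$ by $z(x^*)=z(x^{(0)})z(x^{(1)})\overline{z(x^{(2)})}$. This extension respects products, and $z_\xi(x^*)=\psi(\xi x^*)$.

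For a small $\eta=\eta(\alpha)>0$, put
$$\mu'=(1-\eta)\mu+\eta\delta_{x^*},\qquad\tau=\frac{10\eta}\alpha\le\frac12,\qquad N=\Big\lceil\frac L{H+2\eta}\Big\rceil .$$
We claim that
$$(1-\tau)\,v_{\mu'}(z)\le(1-\eta)\,v(z)\qquad(z\in G),\tag{7}$$
$$N(1-\tau)\operatorname{Ent}(\mu')\ge(1+c)L.\tag{8}$$

For (7), let $\zeta=\sum_x\mu(x)z(x)$. Each $x\in\Omega$ satisfies $|z(x)-\zeta|\le\sqrt{v(z)/\alpha}$. Since $|z(x^*)-z(x^{(0)})|=|z(x^{(1)})-z(x^{(2)})|$, we get $|z(x^*)-\zeta|\le3\sqrt{v(z)/\alpha}$. By (6), $v_{\mu'}(z)\le(1+9\eta/\alpha)v(z)$, and (7) follows.

For (8), note that $\operatorname{Ent}(\mu')\ge(1-\eta)H+\eta\log(1/\eta)$, because $x^*\notin\Omega$. If $\eta$ is small enough in terms of $\alpha$, then
$$(1-\tau)\operatorname{Ent}(\mu')\ge H-(\tau+\eta)\log\frac1\alpha+\frac\eta2\log\frac1\eta\ge H+4\eta .$$
This gives (8). We fix such an $\eta$, and put
$$m=\lfloor\sqrt L\rfloor,\qquad n_0=N+m,\qquad n_1=\lceil2L/H_2\rceil .$$
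Note that $n_0\le L/(H+\eta)$. In particular $n_0$ is smaller than the cutoff time by a constant factor.

### 4.2. Energy

For $z\in G$ define
$$\Gamma(z)=-\log\big(1-(1-\eta)v(z)\big).$$
Clearly $\Gamma(\bar z)=\Gamma(z)$.

**Lemma 7.** *For $z,z'\in G$:*

1. $(1-\eta)v(z)\le\Gamma(z)\le v(z)\log(1/\eta)$.
2. $1-(1-\eta/2)v(z)\le\exp\big(-(1+\eta/2)\Gamma(z)\big)$.
3. $\frac12\big(\Gamma(zz')+\Gamma(z\overline{z'})\big)\le\Gamma(z)+\Gamma(z')+3\eta^{-2}\Gamma(z)\Gamma(z')$.

*Proof.* Part 1 follows from the convexity of $g(t)=-\log(1-(1-\eta)t)$ on $[0,1]$. Part 2 follows from Bernoulli's inequality:
$$(1-(1-\eta)v)^{1+\eta/2}\ge1-(1+\eta/2)(1-\eta)v\ge1-(1-\eta/2)v .$$

For part 3, extend $g$ to $[0,\infty)$ by its quadratic Taylor polynomial at $1$. Then $g$ is increasing, $g(0)=0$, and $0\le g''\le\lambda$, where $\lambda=(1-\eta)^2/\eta^2$.

Let $\theta$ and $\theta'$ be the arguments of $z(b_0)\overline{z(b_1)}$ and $z'(b_0)\overline{z'(b_1)}$. Then $v(z)=\mathbb E(1-\cos\theta)$, and similarly for $z'$. Moreover $v(zz')=U+U'$ and $v(z\overline{z'})=U-U'$, where
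$$U=\mathbb E(1-\cos\theta\cos\theta')\le v(z)+v(z'),\qquad U'=\mathbb E(\sin\theta\sin\theta').$$
Since $\sin^2\theta\le2(1-\cos\theta)$, Cauchy–Schwarz gives $U'^2\le4v(z)v(z')$. We also have $g(t+t')\le g(t)+g(t')+\lambda tt'$ for $t,t'\ge0$. Therefore
$$\frac{g(U+U')+g(U-U')}2\le g(U)+\frac{\lambda U'^2}2\le\Gamma(z)+\Gamma(z')+3\lambda v(z)v(z').$$
Now apply part 1. ∎

For a given multiplier $a$, define
$$\mathcal E_n(\xi)=\min_{y\in G}\sum_{i<n}\Gamma(z_{\xi a^i}\,y),\qquad\mathcal E(\xi)=\mathcal E_{n_0}(\xi).$$
We call $\mathcal E(\xi)$ the *energy* of $\xi$. The quantity $\mathcal E_n(\xi)$ is non-decreasing in $n$. The minimum over $y$ will allow us to condition on the empirical distribution of the steps.

**Lemma 8.** *There are constants $c_0>0$ and $B\ge1$ such that, outside a negligible set of multipliers,*
$$\#\{\xi\in\mathbb F:\mathcal E_N(\xi)\le E\}\le L^Be^E\qquad(0\le E\le c_0L).$$

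*Proof.* Choose a random set $J\subset\{0,\dots,N-1\}$ by keeping each index independently with probability $1-\tau$. Given $J$, choose $b\in\mathbb F^N$ with independent coordinates of law $\mu'$ on $J$ and zero coordinates elsewhere.

Let $\sigma_J$ be the conditional law of $b$, restricted to its atoms of size at most $1/q$. Let $\varepsilon_J$ be the mass removed. The variable $\sum_{i\in J}\log(1/\mu'(b_i))$ is a sum of $N$ independent bounded variables. By (8) its mean is at least $(1+c)L$. Hoeffding's inequality gives $c_0>0$ such that
$$\mathbb E_J\,\varepsilon_J\le e^{-2c_0L}.$$
By Lemma 4 and Markov's inequality, outside a negligible set of $a$ we have
$$\mathbb E_J\operatorname{Col}_a(\sigma_J)\le NL^{A+1}.\tag{9}$$

Fix such an $a$. For $y\in G$ put
$$F_J(\xi,y)=\sum_b\sigma_J(b)\,\psi(\xi P_b(a))\prod_{i\in J}y(b_i).$$
Without the restriction to small atoms, this sum would factor over $i\in J$. Hence
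$$\prod_{i\in J}\big(1-v_{\mu'}(z_{\xi a^i}y)\big)\le2|F_J(\xi,y)|^2+2\varepsilon_J .$$
The average of the left side over $J$ is $\prod_{i<N}\big(1-(1-\tau)v_{\mu'}(z_{\xi a^i}y)\big)$. So (7) gives
$$\exp\Big(-\sum_{i<N}\Gamma(z_{\xi a^i}y)\Big)\le2\,\mathbb E_J|F_J(\xi,y)|^2+2e^{-2c_0L}.$$

Let $E\le c_0L$. If $\sum_{i<N}\Gamma(z_{\xi a^i}y)\le E+1$, it follows that $\mathbb E_J|F_J(\xi,y)|^2\ge e^{-E-1}/4$. By Lemma 4 and (9), for each fixed $y$ this happens for at most $4e^{E+1}NL^{A+1}$ frequencies $\xi$.

Finally, $\Gamma$ is $(2/\eta)$-Lipschitz in the supremum norm. The group $G$ has an $\eta/(2N)$-net with at most $(CL)^\kappa$ points. Restricting $y$ to this net increases the minimum defining $\mathcal E_N$ by at most $1$. Summing over the net proves the lemma with $B=A+1/\alpha+3$. ∎

## 5. Removing the polynomial loss

Call a nonzero frequency $\xi$ *low* if $\mathcal E(\xi)\le c_0L$, and *high* otherwise.

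**Proposition 9.** *Outside a negligible set of multipliers, every $\xi\ne0$ satisfies $\mathcal E(\xi)\ge\frac13\log L$, and*
$$\#\{\xi\ne0:\mathcal E(\xi)\le E\}\le e^{(1+\eta/8)E}\qquad(0\le E\le c_0L).$$
*Consequently*
$$\sum_{\xi\ \mathrm{low}}e^{-(1+\eta/4)\mathcal E(\xi)}\le CL^{-\eta/24}.\tag{10}$$

*Proof.* Assume that $a$ satisfies Lemma 8 and is $m$-free. The second condition excludes at most $m5^m$ multipliers, which is a negligible set.

Put $\gamma=\eta/8$. Let $0\le E\le c_0L$, and suppose that
$$S=\{\xi\ne0:\mathcal E(\xi)\le E\}$$
is nonempty. We must show that $E\ge\frac13\log L$ and $\log|S|\le(1+\gamma)E$.

Since $\mathcal E_N\le\mathcal E$, Lemma 8 gives $|S|\le L^Be^E$. This settles the case $E\ge(B/\gamma)\log L$. So assume that $E<(B/\gamma)\log L$. Then $|S|\le m^R$ with $R=3(B+B/\gamma)$.

Put $s=\lceil12(B+3)/\gamma\rceil$. Let $X_l=\epsilon_la^{j_l}\xi_l$, for $1\le l\le s$, be independent and distributed as in Proposition 5. Put $W=X_1+\dots+X_s$.

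**The energy of $W$.** For $\xi\in S$, let $y_\xi\in G$ attain the minimum defining $\mathcal E(\xi)$. For $i<N$ put
$$Z_{l,i}=\big(z_{\xi_la^{i+j_l}}\,y_{\xi_l}\big)^{\epsilon_l},\qquad\beta_i=\mathbb E\,\Gamma(Z_{1,i}).$$
All indices $i+j_l$ are less than $n_0$. Therefore
$$\sum_{i<N}\beta_i\le E,\qquad\beta_i\le E/m,\tag{11}$$
where the second bound comes from averaging over $j_1$.

For fixed $i$, the variables $Z_{1,i},\dots,Z_{s,i}$ are independent, and each has the same law as its conjugate. For independent $G$-valued variables $Z,Z'$ with this symmetry, Lemma 7(3) says that
$$1+3\eta^{-2}\mathbb E\Gamma(ZZ')\le\big(1+3\eta^{-2}\mathbb E\Gamma(Z)\big)\big(1+3\eta^{-2}\mathbb E\Gamma(Z')\big).$$
By induction,
$$\mathbb E\,\Gamma\Big(\prod_lZ_{l,i}\Big)\le\frac{(1+3\eta^{-2}\beta_i)^s-1}{3\eta^{-2}}\le s\beta_i(1+3\eta^{-2}\beta_i)^s .$$
Now $\prod_lZ_{l,i}=z_{Wa^i}\,y$, where $y=\prod_ly_{\xi_l}^{\epsilon_l}$ does not depend on $i$. Summing over $i<N$ and using (11) gives
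$$\mathbb E\,\mathcal E_N(W)\le sE\,(1+3\eta^{-2}E/m)^s\le sE+1 .$$
The last step holds because $s$ is a constant, $E=O(\log L)$ and $m=\lfloor\sqrt L\rfloor$.

**The entropy of $W$.** Put $Q=\lceil\mathcal E_N(W)\rceil$. Given $Q=j$, the variable $W$ takes at most $L^Be^j$ values. For $j\le c_0L$ this is Lemma 8. For $j>c_0L$ it holds because $W$ takes at most $(2m|S|)^s=L^{O(1)}$ values in total. Since $Q$ takes at most $CL$ values,
$$\operatorname{Ent}(W)\le\operatorname{Ent}(Q)+B\log L+\mathbb EQ\le sE+(B+3)\log L .$$
Proposition 5, with $\gamma/12$ in place of $\gamma$, now gives
$$\operatorname{Ent}(X_1)\le E+\frac\gamma{12}\log L+\frac\gamma{12}\log m\le E+\frac\gamma8\log L .$$

Conditioning on $(\epsilon_1,j_1)$ shows that $\operatorname{Ent}(X_1)\ge\log|S|$. Conditioning on $(\epsilon_1,\xi_1)$ shows that $\operatorname{Ent}(X_1)\ge\log m$, because $\xi_1\ne0$ and $1,a,\dots,a^{m-1}$ are distinct. The second bound gives
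$$E\ge\log m-\tfrac18\log L\ge\tfrac13\log L .$$
The first then gives $\log|S|\le E+\frac\gamma8\log L\le(1+\gamma)E$, as required.

For (10), group the low frequencies by $j=\lceil\mathcal E(\xi)\rceil$. The sum is at most
$$\sum_{j\ge\frac13\log L}e^{(1+\gamma)j}e^{-(1+2\gamma)(j-1)}\le CL^{-\gamma/3}.\qquad∎$$

We need only one fact about high frequencies. By Lemma 7(1) and $n_1\le CL$, there is $c_1>0$ such that
$$\sum_{i<n}v(z_{\xi a^i}\,y)\ge2c_1n\qquad(\xi\text{ high},\ y\in G,\ n_0\le n\le n_1).\tag{12}$$

## 6. Total variation

The *type* of $b\in\Omega^n$ is the vector $t=(t_x)_{x\in\Omega}$, where $t_x$ counts the occurrences of $x$ in $b$. Let $M_t$ be the number of words of type $t$. Write $\mathbb E_t$ for expectation over a uniformly random word of type $t$, and put
$$\widehat U_t(\xi)=\mathbb E_t\,\psi(\xi P_b(a)).$$
In this section let
$$k=\big\lceil8c_1^{-1}(A+\kappa+3)\log L\big\rceil .$$
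Call a type of length $n\in[n_0,n_1]$ *good* if
$$t_x/n\ge(1-\eta/2)\mu(x)\ \text{ for all }x\in\Omega,\qquad M_t\ge q\,(2/\alpha)^{2k}.\tag{13}$$
We show that $P_b(a)$ is almost uniform given any good type. Throughout, we abbreviate $z_{\xi a^i}$ to $z^{(i)}$.

**Lemma 10.** *For every good type $t$, every $a$ and every $\xi$,*
$$|\widehat U_t(\xi)|^2\le Ce^{-(1+\eta/4)\mathcal E(\xi)}.$$

*Proof.* Put $\rho=t/n$. Let $p_t$ be the probability that a word with law $\rho^{\otimes n}$ has type $t$. Stirling's formula gives $p_t\ge cn^{-(\kappa-1)/2}$. Orthogonality with respect to the Haar probability measure on $G$ gives
$$p_t\,\widehat U_t(\xi)=\int_G\ \prod_{x}y(x)^{-t_x}\prod_{i<n}\Big(\sum_x\rho(x)z^{(i)}(x)y(x)\Big)\,dy .$$
By (6) and (13), $v_\rho\ge(1-\eta/2)v$. Lemma 7(2) therefore bounds the modulus of the integrand by
$$\exp\Big(-\frac{1+\eta/2}2\sum_{i<n}\Gamma(z^{(i)}y)\Big)\le e^{-(1+\eta/4)\mathcal E(\xi)/2}\prod_{i<n}e^{-\eta\Gamma(z^{(i)}y)/8}.$$
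By Hölder's inequality and translation invariance,
$$\int_G\prod_{i<n}e^{-\eta\Gamma(z^{(i)}y)/8}\,dy\le\int_Ge^{-\eta n\Gamma(y)/8}\,dy .$$
Fix $x'\in\Omega$. By (6) and Lemma 7(1), $\Gamma(y)\ge c\sum_{x\ne x'}|y(x)-y(x')|^2$. So the last integral is at most $Cn^{-(\kappa-1)/2}$. Dividing by $p_t$ and squaring proves the lemma. ∎

**Lemma 11.** *Outside a negligible set of multipliers, every good type $t$ satisfies*
$$\sum_{\xi\ \mathrm{high}}|\widehat U_t(\xi)|^2\le L^{-1}.$$

*Proof.* Fix a good type $t$ of length $n$, and let $b$ be a uniform word of type $t$. Let $J=(i_1,j_1,\dots,i_k,j_k)$ be a list of distinct indices less than $n$. Write $b_J$ for the corresponding letters of $b$.

Reveal these letters one at a time. At each step, each $x\in\Omega$ has conditional probability at least
$$(t_x-2k)/n\ge\mu(x)/2.\tag{14}$$
Hence, given $b_J$, the word $b$ is uniform on a set of size at least $M_t(\alpha/2)^{2k}\ge q$. Put
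$$D_J(\xi)=\mathbb E_t\Big|\mathbb E_t\big[\psi(\xi P_b(a))\mid b_J\big]\Big|^2 .$$
Lemma 4 gives
$$\mathbb E_a\sum_\xi D_J(\xi)\le n.\tag{15}$$

The law of $b$ is invariant under swapping $b_{i_l}$ and $b_{j_l}$. Averaging over all combinations of these swaps gives
$$\widehat U_t(\xi)=\mathbb E_t\Big[\prod_{i\notin J}z^{(i)}(b_i)\prod_{l=1}^kY_l\Big],$$
where
$$Y_l=\frac{z^{(i_l)}(b_{i_l})\,z^{(j_l)}(b_{j_l})+z^{(i_l)}(b_{j_l})\,z^{(j_l)}(b_{i_l})}2 .$$
With $\zeta_l=z^{(i_l)}\overline{z^{(j_l)}}\in G$, we have
$$|Y_l|^2=1-\tfrac14|\zeta_l(b_{i_l})-\zeta_l(b_{j_l})|^2 .$$
By (14) and (6), the expectation of $|Y_l|^2$ given the earlier pairs is at most $1-v(\zeta_l)/8$. Conditioning on $b_J$ and applying Cauchy–Schwarz, we get
$$|\widehat U_t(\xi)|^2\le D_J(\xi)\,\mathbb E_t\prod_l|Y_l|^2\le D_J(\xi)\exp\Big(-\frac18\sum_lv(\zeta_l)\Big).\tag{16}$$

Now let $\xi$ be high, and choose $J$ uniformly at random. Applying (12) with $y=\overline{z^{(j)}}$ for each $j$ shows that $\mathbb E_J\,v(\zeta_l)\ge2c_1$. Since $0\le v\le1$, the event $\sum_lv(\zeta_l)\ge c_1k$ has probability at least $c_1$. Integrating (16) over this event gives
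$$c_1|\widehat U_t(\xi)|^2\le e^{-c_1k/8}\,\mathbb E_JD_J(\xi).$$

There are at most $(n_1+1)^\kappa$ good types, counting all lengths. So (15) and the choice of $k$ give
$$\mathbb E_a\sum_{t\ \mathrm{good}}\ \sum_{\xi\ \mathrm{high}}|\widehat U_t(\xi)|^2\le CL^{\kappa+1}e^{-c_1k/8}\le CL^{-A-2}.$$
Markov's inequality finishes the proof. ∎

*Proof of (1).* For the lower bound, at most $q/L$ words satisfy $I_n\le L-\log L$, since each has probability at least $L/q$. Their images under $b\mapsto P_b(a)$ form a set of uniform measure at most $1/L$. The $\mu_a^{(n)}$-measure of this set is at least $\mathbb P(I_n\le L-\log L)$. This proves the lower bound for every $a$.

For the upper bound, discard the negligible sets in Proposition 9 and Lemma 11. First let $n_0\le n\le n_1$. By (10) and Lemmas 10 and 11, every good type satisfies
$$\sum_{\xi\ne0}|\widehat U_t(\xi)|^2\le CL^{-\eta/24}.$$
A word with law $\mu^{\otimes n}$ is uniform given its type. So Parseval's identity, Cauchy–Schwarz and convexity of total variation give
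$$d_a(n)\le\mathbb P(\text{the type of }b\text{ is not good})+CL^{-\eta/48}.$$

By Hoeffding's inequality, the first condition in (13) fails with probability at most $Ce^{-cL}$. Types of probability less than $(n+1)^{-\kappa-1}$ have total probability at most $1/(n+1)$. If $b$ has any other type $t$, then the probability of that type is
$$M_te^{-I_n}\ge(n+1)^{-\kappa-1}.$$
In this case, failure of the second condition in (13) forces $I_n\le L+C\log L$. Hence
$$d_a(n)\le\mathbb P(I_n\le L+C\log L)+CL^{-\eta/48}\qquad(n_0\le n\le n_1).\tag{17}$$

If $n<n_0$, then $nH\le LH/(H+\eta)$. So $\mathbb P(I_n\le L)\ge1-e^{-cL}$, and the upper bound in (1) is trivial. If $n>n_1$, use $d_a(n)\le d_a(n_1)$, then (17), and the estimate $\mathbb P(I_{n_1}\le L+C\log L)\le e^{-cL}$. Thus (1) holds for all $n$, with exponent $\eta/50$. ∎

## 7. The $\ell^2$ estimate

The lower bound in (2) follows from $\|\mu_a^{(n)}\|_2^2\ge\|\mu^{\otimes n}\|_2^2=e^{-nH_2}$. We now prove the upper bound.

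Write $v_i=v(z_{\xi a^i})$. For an integer $k\ge0$ put
$$\Lambda_k(\xi)=\sum_{|J|=k}\ \prod_{i\in J}v_i\prod_{i\notin J}(1-v_i)\ \ge0,$$
where $J$ ranges over subsets of $\{0,\dots,n-1\}$. By Parseval's identity,
$$\chi_a^2(n)=\sum_{\xi\ne0}\Lambda_0(\xi).$$

Let $\nu$ be the law of $b_0-b_1$, so that $\nu(0)=e^{-H_2}\ge\alpha$. Put
$$\phi(x)=\frac{\mathbf 1\{x=0\}}{\nu(0)}-1 .$$
Under $\nu$, the function $\phi$ has mean $0$ and variance $\phi(0)\le1/\alpha$. Moreover
$$\sum_x\nu(x)\psi(\xi x)=1-v(z_\xi),\qquad\sum_x\nu(x)\phi(x)\psi(\xi x)=v(z_\xi).$$

Let $w\in\mathbb F^n$ have law $\nu^{\otimes n}$, and put $Q_k=\sum_{|J|=k}\prod_{i\in J}\phi(w_i)$. Then $\Lambda_k(\xi)=\mathbb E[Q_k\,\psi(\xi P_w(a))]$. Summing over $\xi$ and separating the term $w=0$ gives
$$\sum_\xi\Lambda_k(\xi)=\binom nk\phi(0)^k\,qe^{-nH_2}+R_{n,k}(a),\tag{18}$$
where
$$R_{n,k}(a)=q\,\mathbb E\big[Q_k\,\mathbf 1\{w\ne0,\ P_w(a)=0\}\big].$$
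The summands of $Q_k$ are orthogonal, so $\mathbb EQ_k^2\le(n/\alpha)^k$. Counting the roots of $P_w$ gives
$$\mathbb E_a|R_{n,k}(a)|\le n\,\mathbb E|Q_k|\le n(n/\alpha)^{k/2}.$$

Fix the constant $k_*=2\lceil A\rceil+8$. By Markov's inequality and a union bound, outside a negligible set of $a$,
$$|R_{n,k}(a)|\le L^{A+3+k/2}\qquad(n\le n_1,\ k\in\{0,k_*\}).\tag{19}$$
Assume that $a$ satisfies (19) and Proposition 9.

Let $n_0\le n\le n_1$. Lemma 7(2) gives $\Lambda_0(\xi)\le e^{-(1+\eta/2)\mathcal E(\xi)}$. So by (10), the low frequencies contribute at most $CL^{-\eta/24}$ to $\chi^2_a(n)$.

For high $\xi$, use $0\le v_i\le1$ and (12) with $y=1$ to get
$$\Lambda_{k_*}(\xi)\ge\Lambda_0(\xi)\sum_{|J|=k_*}\prod_{i\in J}v_i\ge\Lambda_0(\xi)\,\frac{\big(\sum_iv_i-k_*\big)^{k_*}}{k_*!}\ge cn^{k_*}\Lambda_0(\xi).$$
By (18) and (19),
$$\sum_{\xi\ \mathrm{high}}\Lambda_0(\xi)\le Cqe^{-nH_2}+CL^{A+3-k_*/2}\le Cqe^{-nH_2}+C/L .$$
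Hence $\chi_a^2(n)\le Cqe^{-nH_2}+CL^{-\eta/24}$ for $n_0\le n\le n_1$.

If $n<n_0$, then $qe^{-nH_2}\ge e^{cL}$. The case $k=0$ of (18) and (19) then gives $\chi_a^2(n)\le2qe^{-nH_2}$. If $n>n_1$, use monotonicity and $qe^{-n_1H_2}\le1/q$. This proves (2).

We have discarded at most $CqL^{-A-1}\le q/L^A$ multipliers in all. The proof of Theorem 1 is complete. ∎

## 8. Proofs of Corollary 2 and Theorem 3

*Proof of Corollary 2.* For large $p$, reduction modulo $p$ is injective on the support of $\mu$, and the image is neither a point nor all of $\mathbb F_p$. So Theorem 1 applies, with the same $H$, $H_2$ and $V$.

Suppose $V>0$. The Berry–Esseen theorem gives, uniformly in $x$,
$$\mathbb P(I_n\le x)=\Phi\Big(\frac{x-nH}{\sqrt{nV}}\Big)+O_\mu(n^{-1/2}).$$
For $n\ge L/(2H)$, changing $x$ by $O(\log L)$ changes the main term by $O(L^{-1/2}\log L)$. So (1) gives the asserted approximation in this range, after decreasing $c$.

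Both $d_a(n)$ and $\Phi((L-nH)/\sqrt{nV})$ are non-increasing in $n$, and both are $1-O(L^{-c})$ at $n=\lceil L/(2H)\rceil$. This covers smaller $n$, after decreasing $c$ again. Inverting the approximation gives the formula for $T_a(\delta)$.

Part 3 follows directly from (2). If $V=0$, then $H=H_2=\log\kappa$. Part 2 then follows from (2) and
$$1-\kappa^n/p\le d_a(n)\le\tfrac12\sqrt{\chi_a^2(n)}.\qquad∎$$

*Proof of Theorem 3.* The proof of the lower bound in (1) used no assumption on $\Omega$ or $a$. Together with Hoeffding's inequality, it gives the first assertion.

The condition on cosets entered the proof of (17) only in §4.1, to construct $\mu'$, $\tau$ and $N$ satisfying (7) and (8). Allow all constants to depend also on $\varepsilon$, and take instead
$$\mu'=\mu,\qquad\tau=\eta=\varepsilon/8,\qquad N=\lceil(1+\varepsilon/2)L/H\rceil .$$
No extra point $x^*$ is needed. Now (7) is an equality, and (8) holds because $(1-\varepsilon/8)(1+\varepsilon/2)\ge1+\varepsilon/4$. So (17) holds on $[n_0,n_1]$, with $n_0=N+m$, outside a negligible set of multipliers.

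For large $q$, this interval contains $n=\lceil(1+\varepsilon)L/H\rceil$. At that time the right side of (17) is at most $\varepsilon$, by Hoeffding's inequality. Monotonicity of $d_a$ finishes the proof. ∎
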